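\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Orbit Equivalence and Isomorphic Crossed Products]{The Crossed Product of a Minimal Cantor $\Z^d$-System Need Not Determine Its Orbit Equivalence Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Giordano, Putnam and Skau, minimal homeomorphisms of the Cantor set with isomorphic crossed products are orbit equivalent. We show that this holds for free minimal actions of $\Z^d$ if and only if $d\leq 3$. For each $d\geq 4$ we construct a C*-algebra for which the orbit equivalence classes of $\Z^d$-actions having it as crossed product correspond exactly to the subgroups of an infinite direct sum of cyclic groups of order $\lfloor d/2\rfloor!$. Continuum many of these actions are pairwise not even stably orbit equivalent. We also show that the ordered group of coinvariants is determined by the crossed product only when $d=1$.
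\end{abstract}

\maketitle

\section{Introduction}

This paper determines the dimensions $d$ in which the crossed product of a free minimal action of $\Z^d$ on the Cantor set remembers the orbits of the action. For $d=1$, Giordano, Putnam and Skau proved that isomorphism of crossed products is the same as strong orbit equivalence \cite{GPS}. The two sides of their theorem have since been understood separately for every $d$: the actions are classified up to orbit equivalence in \cite{GMPS}, and their crossed products are classified by the Elliott invariant \cite{Szabo,TWW}. Our main result is that, from dimension four on, the second classification does not refine the first, and we measure the discrepancy exactly. We first fix our terminology and describe the results. The next section bounds the discrepancy and gives a method for changing the orbits of a system while controlling its crossed product. The last section shows that the bound is, in general, the only constraint.

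Throughout, a \emph{system} $(X,\varphi,\Z^d)$ is a free minimal action $\varphi$ of $\Z^d$ by homeomorphisms of a Cantor set $X$. We write $A_\varphi=C(X)\rtimes_\varphi\Z^d$, and $M(\varphi)$ for the simplex of invariant probability measures. The tracial states of $A_\varphi$ are the traces $\tau_\mu$ induced by the measures $\mu\in M(\varphi)$. The group of coinvariants
\[
G(\varphi)=C(X,\Z)/\langle f-f\circ\varphi^v : f\in C(X,\Z),\ v\in\Z^d\rangle
\]
is ordered by the classes of nonnegative functions.

\begin{definition}
Two systems $(X,\varphi,\Z^d)$ and $(Y,\psi,\Z^d)$ are \emph{stably orbit equivalent} if there is a homeomorphism $h$ from a nonempty clopen set $U\subseteq X$ onto a clopen set $U'\subseteq Y$ such that two points of $U$ lie in one $\varphi$-orbit exactly when their images lie in one $\psi$-orbit. They are \emph{orbit equivalent} if one can take $U=X$ and $U'=Y$.
\end{definition}

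\begin{definition}
The \emph{frequency group} $D(\varphi)$ is the group of functions $\mu\mapsto\int f\,d\mu$ on $M(\varphi)$, where $f\in C(X,\Z)$. The \emph{trace group} $\Lambda(\varphi)$ is the group of functions $\mu\mapsto\tau_\mu(\xi)$, where $\xi\in K_0(A_\varphi)$. For a uniquely ergodic system, both are subgroups of $\R$.
\end{definition}

Give $D(\varphi)$ the strict pointwise order and the order unit $1$. Giordano, Matui, Putnam and Skau proved that two systems are orbit equivalent if and only if their frequency groups are isomorphic as unital ordered groups \cite[Section 2]{GMPS}. In particular, two uniquely ergodic systems are orbit equivalent if and only if their frequency groups are equal.

Latr\'emoli\`ere and Ormes \cite{LO} studied bounded orbit injection equivalence, a relation introduced in \cite{Lightwood} which implies stable orbit equivalence. They characterized it by Morita equivalences of crossed products that respect the subalgebras of continuous functions, and they proved that it preserves the ordered group $G(\varphi)$. They pointed out that for $d>1$ it was not known how $G(\varphi)$ is related to the algebra $A_\varphi$ alone. We answer the two resulting questions: does $A_\varphi$ determine $G(\varphi)$, and does it at least determine the quotient $D(\varphi)$, that is, the orbit equivalence class? For minimal diffeomorphisms of connected manifolds, where orbit equivalence is far more rigid, Phillips showed that the crossed product does not determine the orbits \cite{Phillips07}.

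Put $m=\lfloor d/2\rfloor$. Connes' index theorem gives the inclusions
\begin{equation}\label{eq:bound}
m!\,\Lambda(\varphi)\subseteq D(\varphi)\subseteq\Lambda(\varphi).
\end{equation}
This is essentially known; see \cite[Remark 9.6]{ADRS}, \cite{BKL} for $d=3$, and \cite{Matui} for $d\leq5$. For $d\leq3$ it follows that isomorphism of crossed products implies orbit equivalence.

We prove in Theorem \ref{thm:main} that nothing beyond (\ref{eq:bound}) is true in general. For every $d\geq4$ and every nonempty countable set $I$, there is a C*-algebra $A$ with a unique trace whose trace group $\Lambda$ satisfies $\Lambda/m!\,\Lambda\cong\bigoplus_I\Z/m!\,\Z$, and \emph{every} group between $m!\,\Lambda$ and $\Lambda$ is the frequency group of a $\Z^d$-system with crossed product $A$. This lists all $\Z^d$-systems with crossed product $A$, up to orbit equivalence. For $d=4$ and $I$ a singleton there are exactly two classes. For $I$ infinite there are continuum many, even up to stable orbit equivalence. The finer invariant $G(\varphi)$ is lost earlier: Theorem \ref{thm:G} gives, for every $d\geq2$, two systems with isomorphic crossed products and non-isomorphic ordered groups of coinvariants.

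The equality $D(\varphi)=\Lambda(\varphi)$ is Bellissard's gap-labelling conjecture. The arguments for it in \cite{BBG,BO,KP} use an integrality property of the Chern character which is not available when $d\geq4$; see \cite{ADRS,LRT,Matui}. Any pair of systems as in our main theorem must include one for which the equality fails, and we construct such a system along the way. Of those papers we use only the rational index formula, which is not in question.

Two constructions drive the proof. The first splits an orbit in two, as in the Denjoy systems of \cite{PSS}. It adds one prescribed frequency, and it adds one free generator to $K_0$. The second is a Toeplitz construction in the manner of \cite{JK}, carried out among lattice connections of constant curvature. The curvature places products of Rieffel projections in the crossed product. A cohomological argument, analogous to the description of null Lagrangians in the calculus of variations, finds all the frequencies which the curvature forces.

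\section{Frequency Groups of Systems with Isomorphic Crossed Products}

We will use classification in the following form. The algebra $A_\varphi$ is unital, simple, separable and nuclear, and satisfies the UCT. It has finite nuclear dimension \cite{Szabo}, and the order on its $K_0$-group is determined by traces \cite{Phillips05}. Hence \cite[Corollary D]{TWW}, which builds on work of Elliott, Gong, Lin and Niu, gives:

\begin{theorem}\label{thm:class}
Let $\varphi$ and $\psi$ be uniquely ergodic systems. If $K_1(A_\varphi)\cong K_1(A_\psi)$, and some group isomorphism $K_0(A_\varphi)\to K_0(A_\psi)$ preserves the trace and the class of the unit, then $A_\varphi\cong A_\psi$.
\end{theorem}

Cohomology of spaces will mean \v{C}ech cohomology, with integer coefficients unless otherwise stated. If a lattice $\Gamma\subseteq\R^d$ acts on a compact space $Z$, its suspension is $\Omega_Z=(Z\times\R^d)/\Gamma$, where $\gamma(z,s)=(\gamma z,s-\gamma)$. When $Z$ is totally disconnected, there is a natural ring isomorphism
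\[
H^*(\Omega_Z)\cong H^*(\Gamma;C(Z,\Z)),
\]
and the group in degree $d$ is the group of coinvariants of $C(Z,\Z)$.

\begin{proposition}\label{prop:bound}
The inclusions (\ref{eq:bound}) hold for every system $(X,\varphi,\Z^d)$. If $d\leq3$, then $\Z^d$-systems with isomorphic crossed products are orbit equivalent.
\end{proposition}

\begin{proof}
The second inclusion comes from $C(X)\subseteq A_\varphi$. For the first we use the index formula (see \cite{BO,KP} and \cite[Section 9]{ADRS}): there is an isomorphism $\xi\mapsto\widehat\xi$ from $K^d(\Omega_X)$ onto $K_0(A_\varphi)$ such that
\[
\tau_\mu(\widehat\xi\,)=\int\operatorname{ch}^{(d)}(\xi)\,d\mu\qquad\text{for all }\mu\in M(\varphi).
\]
Here $\operatorname{ch}^{(d)}(\xi)\in H^d(\Omega_X;\Q)=G(\varphi)\otimes\Q$ is the top component of the Chern character. If $d=2m$, then $m!\operatorname{ch}^{(d)}(\xi)$ is an integral polynomial in the Chern classes of $\xi$. If $d=2m+1$, view $\xi$ as a class on the reduced suspension $\Sigma\Omega_X$. Cup products vanish there, so Newton's identity gives $m!\operatorname{ch}^{(d)}(\xi)=\pm c_{m+1}(\xi)$. In both cases $m!\operatorname{ch}^{(d)}(\xi)$ comes from $G(\varphi)$, which proves (\ref{eq:bound}).

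If $d\leq3$, then $D(\varphi)=\Lambda(\varphi)$. This unital ordered group depends only on $A_\varphi$, and the conclusion follows from \cite{GMPS}.
\end{proof}

We now turn to the construction which changes the frequency group.

\begin{lemma}\label{lem:split}
Let $(X,\varphi,\Z^d)$ be a uniquely ergodic system and let $0<\alpha<1$. Then $\varphi$ is a factor of a uniquely ergodic system $(X',\varphi',\Z^d)$ with $D(\varphi')=D(\varphi)+\Z\alpha$, such that the inclusion $A_\varphi\subseteq A_{\varphi'}$ gives
\[
K_0(A_{\varphi'})=K_0(A_\varphi)\oplus\Z\varepsilon,\qquad K_1(A_{\varphi'})=K_1(A_\varphi),
\]
where $\varepsilon$ has trace $\alpha$.
\end{lemma}

\begin{proof}
The invariant measure $\mu$ has full support and no atoms. Fix $x_0\in X$. We construct clopen partitions $X=U_k\sqcup V_k\sqcup W_k$, with $U_k$ and $V_k$ increasing and $W_k$ decreasing to $\{x_0\}$, such that
\[
a_k=\alpha-\mu(U_k)>0\quad\text{and}\quad b_k=1-\alpha-\mu(V_k)>0.
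\]
Start with $W_0=X$. At step $k$, choose a clopen neighborhood $W_{k+1}\subseteq W_k$ of $x_0$ with diameter less than $1/(k+1)$ and measure $w<\min(a_k,b_k)$. The set $W_k\setminus W_{k+1}$ has measure $a_k+b_k-w>a_k$, so it has a clopen subset with measure in $(a_k-w,a_k)$. Add this subset to $U_k$ and the rest to $V_k$. The open sets $U=\bigcup U_k$ and $V=\bigcup V_k$ partition $X\setminus\{x_0\}$, and $\mu(U)=\alpha$. Since all $a_k$ and $b_k$ are positive, neither set is compact, so both accumulate at $x_0$.

Let $\Z^d$ act in the obvious way on the compact space
\[
X'=\bigl\{(x,\eta)\in X\times\{0,1\}^{\Z^d}:\ \eta_v=1_U(\varphi^vx)\text{ whenever }\varphi^vx\neq x_0\bigr\},
\]
and call the action $\varphi'$. The fibers of $X'\to X$ have two points over the orbit of $x_0$, and one point elsewhere. The one-point fibers are dense, because $U$ and $V$ both accumulate at $x_0$. Every nonempty closed invariant set contains them, so $\varphi'$ is minimal. It is free, and it is uniquely ergodic because the orbit of $x_0$ is null.

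Let $U'$ be the clopen set $\{\eta_0=1\}$, which has measure $\alpha$. A function in $C(X',\Z)$ separates the two points of only finitely many fibers, and it comes from $X$ if it separates none. Each translate of $1_{U'}$ separates exactly one fiber, with jump $1$. Hence
\begin{equation}\label{eq:module}
C(X',\Z)=C(X,\Z)\oplus\bigoplus_{v\in\Z^d}\Z\,1_{\varphi'^vU'}.
\end{equation}
In particular $D(\varphi')=D(\varphi)+\Z\alpha$.

Let $\mathcal K$ be the compact operators on $\ell^2(\Z^d\sqcup\{*\})$, where $\Z^d$ acts by translation and fixes $*$. Define an equivariant $*$-homomorphism
\[
C(X)\oplus c_0(\Z^d)\longrightarrow C(X')\otimes\mathcal K,\qquad f\mapsto f\otimes e_{**},\quad \delta_v\mapsto 1_{\varphi'^vU'}\otimes e_{vv}.
\]
By (\ref{eq:module}) it is an isomorphism on $K$-theory. Applying the Pimsner--Voiculescu sequence and the five lemma $d$ times, we see that the map of crossed products is also an isomorphism on $K$-theory. The first crossed product is the direct sum of $A_\varphi$ and an algebra of compact operators with minimal projection $\delta_0$. The second is $A_{\varphi'}\otimes\mathcal K$. The lemma follows with $\varepsilon=[1_{U'}]$.
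\end{proof}

The main result of this section is obtained by splitting infinitely many orbits.

\begin{theorem}\label{thm:split}
Let $(X,\varphi,\Z^d)$ be a uniquely ergodic system, and let $\Lambda$ be a countable subgroup of $\R$ containing $\Lambda(\varphi)$. There is a C*-algebra $A$ with the following property. For every group $D$ such that
\[
D(\varphi)\subseteq D\quad\text{and}\quad D+\Lambda(\varphi)=\Lambda,
\]
there is a uniquely ergodic $\Z^d$-system $\psi$ with $D(\psi)=D$, $\Lambda(\psi)=\Lambda$ and $A_\psi\cong A$.
\end{theorem}

\begin{proof}
Let $(\alpha_j)$ list each element of $D\cap(0,1)$ infinitely often. Apply Lemma \ref{lem:split} with $\alpha_1,\alpha_2,\ldots$ in turn, and let $\psi$ be the inverse limit. It is a uniquely ergodic system with $D(\psi)=D$. By continuity of $K$-theory, $K_1(A_\psi)=K_1(A_\varphi)$ and
\[
K_0(A_\psi)=K\oplus F_D,
\]
where $K=K_0(A_\varphi)$ and $F_D$ is free abelian on generators $\varepsilon_j$ of trace $\alpha_j$. Thus $\Lambda(\psi)=\Lambda$.

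It remains to see that $A_\psi$ does not depend on $D$. In this paragraph, isomorphisms preserve the trace and are the identity on $K$. Let $F_0$ be a free abelian group of countably infinite rank on which the trace is zero. Subtracting from each $\varepsilon_j$ the first generator with the same trace, unless it is that generator, splits off a copy of $F_0$ from $F_D$. Since $F_0\cong F_0\oplus F_0$, we get $K\oplus F_D\cong K\oplus F_D\oplus F_0$. Let $D'$ be another group as in the statement. The trace maps $K\oplus F_D$ onto $\Lambda$, so we can subtract from each generator of $F_{D'}$ an element of $K\oplus F_D$ with the same trace. This gives
\[
K\oplus F_D\oplus F_{D'}\cong K\oplus F_D\oplus F_0\cong K\oplus F_D.
\]
By symmetry $K\oplus F_D\cong K\oplus F_{D'}$. The class of the unit lies in $K$, so Theorem \ref{thm:class} applies.
\end{proof}

\section{Orbit Equivalence Classes within a Single C*-algebra}

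To make full use of Theorem \ref{thm:split} we need a system $\varphi$ and a group $\Lambda$, not divisible by $m!$, such that $D(\varphi)\subseteq m!\,\Lambda$ and $\Lambda(\varphi)+m!\,\Lambda=\Lambda$. This calls for control of all the frequencies of $\varphi$ at once. The first three subsections provide it.

\subsection{Labelings of Constant Curvature}

Fix $d\geq4$, so that $m\geq2$. Fix a prime $p>m$ and put $R=\Z[1/p]$. Let $I$ be a nonempty countable set, and choose algebraically independent numbers $t_{i,k}\in(0,1)$ for $i\in I$ and $1\leq k\leq m$. For $u,v\in\R^d$ set
\[
B^i(u,v)=\sum_{k=1}^m t_{i,k}\,u_{2k-1}v_{2k},\qquad
\omega^i=\sum_{k=1}^m t_{i,k}\,ds_{2k-1}\wedge ds_{2k},\qquad
P_i=\prod_{k=1}^m t_{i,k}.
\]

\begin{definition}
The group of \emph{periods} $\Pi\subseteq\R$ is the $R$-module generated by $1$ and the coefficients of all the forms $\omega^{i_1}\wedge\cdots\wedge\omega^{i_k}$, with repeated indices allowed.
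\end{definition}

A period is a polynomial in the $t_{i,k}$. The monomial $P_i$ occurs in only one of the above forms, namely $(\omega^i)^m=m!\,P_i\,ds_1\wedge\cdots\wedge ds_{2m}$. Hence
\begin{equation}\label{eq:coeff}
P_i\in\Q\Pi,\quad\text{and the coefficient of $P_i$ in every period lies in }m!\,R.
\end{equation}

Let $\mathcal E$ be the set of edges of $\Z^d$, where the edge $(u,j)$ joins $u$ to $u+e_j$. A \emph{cube} is a set of the form $v+[0,M)^d\subseteq\Z^d$, and its edges are those with both ends in it. Put $T=(\R/\Z)^I$, and regard $B=(B^i)_{i\in I}$ as taking values in $T$. A \emph{connection}, on $\Z^d$ or on a cube, is a $T$-valued function on the edges of the form
\[
a_g(u,j)=B(u,e_j)+g(u+e_j)-g(u),
\]
where $g$ is a $T$-valued function on the vertices. The connection determines $g$ up to a constant. Every connection $a$ satisfies
\begin{equation}\label{eq:curv}
a(u,j)+a(u+e_j,k)-a(u+e_k,j)-a(u,k)=B(e_j,e_k)-B(e_k,e_j).
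\end{equation}
The shift $(\sigma^va)(u,j)=a(u+v,j)$ preserves connections, since
\begin{equation}\label{eq:shift}
\sigma^va_g=a_{g^v},\qquad\text{where }g^v(u)=g(u+v)+B(v,u).
\end{equation}

Fix a Cantor set $\mathcal C$ and a continuous surjection $q:\mathcal C\to T$. A \emph{labeling}, of $\Z^d$ or of a cube, is a $\mathcal C$-valued function $y$ on the edges such that $q\circ y$ is a connection.

\begin{lemma}\label{lem:glue}
Labelings of any family of pairwise disjoint cubes have a common extension to a labeling of $\Z^d$.
\end{lemma}

\begin{proof}
On each cube choose a function $g$ defining its connection, and put $g=0$ at the other vertices. On the edges not yet labeled, choose arbitrary lifts of $a_g$ to $\mathcal C$.
\end{proof}

\begin{definition}
Let $L$ be a power of $p$. A \emph{frame} of period $L$ is an $L\Z^d$-invariant family of pairwise disjoint labeled cubes, each contained in one of the cubes $Lv+[0,L)^d$, $v\in\Z^d$. The \emph{space of the frame} is the compact set $Y$ of labelings of $\Z^d$ which extend all of these labelings. Two elements $y,y'\in Y$ are \emph{twins} if they differ on at most one edge and $q\circ y=q\circ y'$.
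\end{definition}

The space of a frame is nonempty by Lemma \ref{lem:glue}, and $L\Z^d$ acts on it by shifts.

\subsection{Functions without Variation}

The next proposition says that if the sum of a function along an orbit cannot be changed by changing one label, then its mean is a period.

\begin{proposition}\label{prop:null}
Let $Y$ be the space of a frame of period $L$, and put $\Gamma=L\Z^d$. Suppose that $f\in C(Y,\Z)$ satisfies
\begin{equation}\label{eq:null}
\sum_{\gamma\in\Gamma}\bigl(f(\sigma^\gamma y)-f(\sigma^\gamma y')\bigr)=0\qquad\text{for all twins }y,y'\in Y.
\end{equation}
Then $L^{-d}\int f\,d\nu\in\Pi$ for every $\Gamma$-invariant probability measure $\nu$ on $Y$.
\end{proposition}

\begin{proof}
Note that $f$ depends on finitely many edges, so the sum in (\ref{eq:null}) is finite. Let $\mathcal A=\{q\circ y:y\in Y\}$. This is the space of all connections with the values prescribed by the frame. We will lift $[f]\in H^d(\Omega_Y)$ to $H^d(\Omega_{\mathcal A})$, find generators of that group, and integrate them.

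\begin{claim}\label{cl:lift}
The class $[f]$ lies in the image of $H^d(\Omega_{\mathcal A})\to H^d(\Omega_Y)$.
\end{claim}

Let $Y^{[k]}$ be the space of tuples $(y_0,\ldots,y_k)\in Y^{k+1}$ with $q\circ y_0=\cdots=q\circ y_k$. Let $N^k\subseteq C(Y^{[k]},\Z)$ consist of the functions vanishing on the diagonal, so that $C(Y^{[k]},\Z)\cong C(Y,\Z)\oplus N^k$ as $\Gamma$-modules. For an edge $e$, let $r_e:Y^{[k]}\to Y^{[k]}$ replace each $y_j(e)$ by $y_0(e)$. This does not change the underlying connection, so it is well defined. The operators $r_e^*$ are commuting idempotents. Order $\mathcal E$ lexicographically, which is translation invariant, and define on $N^k$
\[
\pi_e=(1-r_e^*)\prod_{e'<e}r_{e'}^*.
\]
On any given function only finitely many factors matter, and only finitely many $\pi_e$ are nonzero. The $\pi_e$ are pairwise orthogonal idempotents. Their sum telescopes to $1-\prod_e r_e^*$, which is the identity on $N^k$. Moreover
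\begin{equation}\label{eq:equiv}
(\pi_eh)\circ\sigma^\gamma=\pi_{e+\gamma}(h\circ\sigma^\gamma).
\end{equation}
Since $\Gamma$ acts freely on $\mathcal E$, the module $N^k=\bigoplus_e\pi_eN^k$ is induced from the trivial subgroup. By Poincar\'e duality, $H^j(\Gamma;N^k)\cong H_{d-j}(\Gamma;N^k)=0$ for $j<d$. Thus the diagonal induces isomorphisms
\begin{equation}\label{eq:diag}
H^j(\Omega_{Y^{[k]}})\cong H^j(\Omega_Y)\qquad(j<d).
\end{equation}

The spaces $\Omega_{Y^{[k]}}$ are the iterated fiber products of the surjection of compact Hausdorff spaces $\Omega_Y\to\Omega_{\mathcal A}$. Cohomological descent for proper surjections \cite[Section 5.3]{Deligne} gives a spectral sequence
\[
E_1^{k,j}=H^j(\Omega_{Y^{[k]}})\ \Longrightarrow\ H^{k+j}(\Omega_{\mathcal A}),
\]
in which $d_1$ is the alternating sum of the face maps, and $E_\infty^{0,d}$ is the image of $H^d(\Omega_{\mathcal A})$ in $H^d(\Omega_Y)$. By (\ref{eq:diag}), each row with $j<d$ comes from a constant cosimplicial group, so $E_2^{k,j}=0$ for $k>0$ and $j<d$. Hence $E_\infty^{0,d}=E_2^{0,d}$. It therefore suffices to show that the function $h(y_0,y_1)=f(y_1)-f(y_0)$ is zero in the coinvariants of $C(Y^{[1]},\Z)$.

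We have $h\in N^1$, so $h=\sum_e\pi_eh$. By (\ref{eq:equiv}), it has the same class as
\[
\sum_{e\in\mathcal E_0}\ \sum_{\gamma\in\Gamma}\pi_e(h\circ\sigma^\gamma),
\]
where $\mathcal E_0$ is a set of representatives for $\mathcal E/\Gamma$. Given $(y_0,y_1)$ and $e$, let $w$ agree with $y_0$ on the edges before $e$ and with $y_1$ on the others. Let $w'$ be obtained from $w$ by putting the label $y_0(e)$ on $e$. Then $w,w'\in Y$ are twins, and
\[
\pi_e(h\circ\sigma^\gamma)(y_0,y_1)=f(\sigma^\gamma w)-f(\sigma^\gamma w').
\]
So each inner sum vanishes by (\ref{eq:null}). This proves the claim.

\medskip
The space $\mathcal A$ is a product over $i\in I$. By continuity of \v{C}ech cohomology, each class on $\Omega_{\mathcal A}$ comes from the suspension of a finite subproduct. We replace $\mathcal A$ by such a subproduct, and so assume for the rest of the proof that $I=\{1,\ldots,r\}$.

Let $\mathcal G=\{g\in T^{\Z^d}:a_g\in\mathcal A\}$. Then $g\mapsto(a_g,g(0))$ identifies $\mathcal G$ with $\mathcal A\times T$. In the notation of (\ref{eq:shift}) we have $(g^\gamma)^{\gamma'}=g^{\gamma+\gamma'}+B(\gamma,\gamma')$. It follows that
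\begin{equation}\label{eq:action}
\gamma(g,s)=\bigl(g^\gamma+B(s,\gamma),\,s-\gamma\bigr)
\end{equation}
is an action of $\Gamma$ on $\mathcal G\times\R^d$. The quotient $E$ is a principal $T$-bundle over $\Omega_{\mathcal A}$. Let $c_1,\ldots,c_r\in H^2(\Omega_{\mathcal A})$ be the Euler classes of the corresponding circle bundles. Let $\theta_1,\ldots,\theta_d\in H^1(\Omega_{\mathcal A})$ be the pullbacks of the generators $ds_j/L$ of $H^1(\R^d/\Gamma)$.

\begin{claim}\label{cl:gen}
Every class of degree at most $d$ on $\Omega_{\mathcal A}$ is an integral polynomial in the $c_i$ and the $\theta_j$.
\end{claim}

Let $S$ be the set whose elements are the cubes of the frame and the vertices outside these cubes. Then $\mathcal G$ is a coset of the connected group $T^S$, and so
\[
H^b(\mathcal G\times\R^d)={\textstyle\bigwedge^b}\,\Z[S\times I].
\]
Translations act trivially on cohomology, so $\Gamma$ acts here through its action on $S$. No nonzero element of $\Gamma$ preserves a nonempty finite subset of $S\times I$. Hence the module is free for $b\geq1$, and its cohomology vanishes in degrees below $d$. The Cartan--Leray spectral sequence now shows that $H^j(\R^d/\Gamma)\to H^j(E)$ is onto for $j\leq d$.

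Factor $E\to\Omega_{\mathcal A}$ as $E=E_r\to\cdots\to E_0=\Omega_{\mathcal A}$, where $E_k\to E_{k-1}$ is a circle bundle whose Euler class is the pullback of $c_k$. We have just seen that every class of degree at most $d$ on $E_r$ is a polynomial in the pullbacks of our classes. Suppose that this holds on $E_k$, and let $\xi\in H^j(E_{k-1})$ with $j\leq d$. After subtracting a polynomial, $\xi$ vanishes on $E_k$. By the Gysin sequence it then equals $c_k\xi'$ with $\xi'$ of degree $j-2$. Induction on $j$ gives the assertion on $E_{k-1}$, and the claim follows.

\medskip
It remains to integrate a monomial of degree $d$. Consider the ring homomorphism
\[
\rho:H^*(\Omega_{\mathcal A})\longrightarrow H^*(\Gamma;C(Y,\Z))\longrightarrow H^*(\Gamma;C(Y,\R)).
\]
For $y\in Y$ with connection $a_g$, the $i$th coordinate of $g(\gamma)-g(0)$ depends continuously on $y$. As $Y$ is totally disconnected, it lifts to a function $h_\gamma\in C(Y,\R)$. By (\ref{eq:action}), the pullback to $\Omega_Y$ of the $i$th circle bundle is defined by the cocycle $h_\gamma(y)+B^i(s,\gamma)$ modulo $1$. Up to sign, its Euler class is represented by the coboundary of this real lift, which is the integer-valued cocycle
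\[
(\gamma,\gamma')\longmapsto h_\gamma+h_{\gamma'}\circ\sigma^\gamma-h_{\gamma+\gamma'}-B^i(\gamma,\gamma').
\]
Thus $\rho(c_i)$ is the class of the constant cocycle $\pm B^i$. This is the image of the form $\pm\omega^i$, under the identification of $H^*(\Gamma;\R)$ with the constant forms on $\R^d/\Gamma$. Likewise $\rho(\theta_j)$ is the image of $ds_j/L$. So a monomial of degree $d$ is sent to the image of a form
\[
\pm L^{-l}\,\omega^{i_1}\wedge\cdots\wedge\omega^{i_k}\wedge ds_{j_1}\wedge\cdots\wedge ds_{j_l}=\kappa\,ds_1\wedge\cdots\wedge ds_d
\]
with $\kappa\in\Pi$. In the coinvariants of $C(Y,\R)$ this is the constant function $\pm L^d\kappa$. Together with Claims \ref{cl:lift} and \ref{cl:gen}, this gives $\int f\,d\nu\in L^d\Pi$.
\end{proof}

\subsection{A Uniquely Ergodic Subsystem}

We now choose a sequence of frames so that every frequency which is not forced by Proposition \ref{prop:null} lies outside $\Q\Pi$.

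\begin{proposition}\label{prop:base}
There is a uniquely ergodic system $(X,\varphi,\Z^d)$ such that:
\begin{enumerate}
\item $D(\varphi)\cap\Q\Pi\subseteq\Pi$;
\item $D(\varphi)/(D(\varphi)\cap\Q\Pi)$ is a free abelian group;
\item $P_i\in\Lambda(\varphi)$ for all $i\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O=\Z_p^d$, where $\Z_p$ denotes the $p$-adic integers, and let $\Z^d$ act freely on $O\times\mathcal C^{\mathcal E}$ by $\varphi^v(z,x)=(z+v,\sigma^vx)$. We will construct frames with periods $L_0<L_1<\cdots$ and spaces $Y_0\supseteq Y_1\supseteq\cdots$, starting from the empty frame of period $1$. The sets
\[
X_n=\{(z,\sigma^vy):\ y\in Y_n,\ v\in\Z^d,\ z\equiv v \bmod L_n\}
\]
are nonempty, closed, invariant and decreasing. We put $X=\bigcap X_n$ and $Y_\infty=\bigcap Y_n$.

We need some terminology. An \emph{$n$-block of side $M$}, where $L_n$ divides $M$, is the restriction of an element of $Y_n$ to $[0,M)^d$. By Lemma \ref{lem:glue}, $n$-blocks placed on disjoint cubes with corners in $L_n\Z^d$ have a common extension in $Y_n$. Let $\mathcal F=C(O\times\mathcal C^{\mathcal E},\Z)$ and $Q_n=[-L_n/2,L_n/2]^d\cap\Z^d$. A function $F\in\mathcal F$ has \emph{level $n$} if $F(z,x)$ depends only on $z \bmod L_n$ and on the labels of the edges of $Q_n$. Each $F$ will have level $n$ for all large $n$. If $F$ has level $n$ and $\mu$ is an invariant probability measure on $X_n$, then
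\begin{equation}\label{eq:cell}
\int F\,d\mu=L_n^{-d}\int_{Y_n}\ \sum_{v\in[0,L_n)^d}F(v,\sigma^vy)\,d\nu(y),
\end{equation}
where $\nu$ is the $L_n\Z^d$-invariant measure obtained by conditioning on $z\equiv0 \bmod L_n$.

The \emph{variation} of $F$ at twins $y,y'$ is the integer
\[
\Delta_F(y,y')=\sum_{v\in\Z^d}\bigl(F(v,\sigma^vy)-F(v,\sigma^vy')\bigr).
\]
Suppose that $F$ has level $n$ and $y,y'\in Y_n$. A translation by an element of $L_n\Z^d$ does not change the variation, and it can be chosen so that the edge where $y$ and $y'$ differ starts in $[L_n,2L_n)^d$. We then call the twins \emph{centered}. In that case every cube $v+Q_n$ containing this edge lies in $[0,pL_n)^d$, so the variation depends only on two $n$-blocks of side $pL_n$.

\medskip
\textbf{The construction.} Let $(F_n,\kappa_n)_{n\geq0}$ list each element of the countable set $\mathcal F\times\Q\Pi$ infinitely often. Suppose that the $n$th frame is given. Call $n$ \emph{active} if $F_n$ has level $n$ and has nonzero variation at some twins in $Y_n$. If so, let $b,b'$ be the $n$-blocks of side $pL_n$ of such a centered pair. Otherwise let $b=b'$ be any $n$-block of side $pL_n$. Fix a finite set $\mathcal B$ which is $1/(n+1)$-dense among the $n$-blocks of side $pL_n$, for the supremum metric coming from a metric on $\mathcal C$.

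Let $M_n$ be a large power of $p$, and divide $[0,M_n)^d$ into cubes of side $pL_n$. Place each member of $\mathcal B$ on one of them, place $b$ on all the others, and extend to an $n$-block $\beta$ of side $M_n$. Replacing these copies of $b$ by $b'$ does not change the connection, so it gives another $n$-block $\beta'$. For $F$ of level $n$ put
\[
s_F(\beta)=M_n^{-d}\sum_{v:\ v+Q_n\subseteq[0,M_n)^d}F(v,\sigma^v\beta).
\]
If $n$ is active, each replacement changes the sum for $F_n$ by the same nonzero integer. For large $M_n$ we therefore have $|s_{F_n}(\beta)-s_{F_n}(\beta')|\geq\frac12(pL_n)^{-d}$. Exchanging $\beta$ and $\beta'$ if necessary, we get
\begin{equation}\label{eq:avoid}
|s_{F_n}(\beta)-\kappa_n|\geq\tfrac14(pL_n)^{-d}.
\end{equation}

Let $L_{n+1}>M_n$ be a power of $p$. The next frame consists of the cubes $M_nv+[0,M_n)^d$ with $M_nv\notin L_{n+1}\Z^d$, each labeled by $\beta$, together with those cubes of the $n$th frame which lie in $L_{n+1}\Z^d+[0,M_n)^d$. Then $Y_{n+1}\subseteq Y_n$. By (\ref{eq:cell}) at stage $n+1$, every $F$ of level $n$ and every invariant probability measure $\mu$ on $X_{n+1}$ satisfy
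\begin{equation}\label{eq:approx}
\Bigl|\int F\,d\mu-s_F(\beta)\Bigr|\leq\epsilon_n\|F\|_\infty,\qquad\text{where }\epsilon_n=\frac{dL_n}{M_n}+2\Bigl(\frac{M_n}{L_{n+1}}\Bigr)^d.
\end{equation}
The first term of $\epsilon_n$ accounts for the boundaries of the cubes of side $M_n$, and the second for the one cube in each period which is not labeled by $\beta$. We choose $M_n$ and $L_{n+1}$ so large that $\epsilon_n<1/(n+1)$ and $\epsilon_n\|F_n\|_\infty<\frac14(pL_n)^{-d}$.

\medskip
\textbf{The system.} By (\ref{eq:approx}), $X$ carries a unique invariant probability measure $\mu$. Every point of $X$ can be written as $(z,\sigma^vy)$ with $y\in Y_n$, $v\in[L_n,2L_n)^d$ and $z\equiv v \bmod L_n$. The restriction of $y$ to $[0,pL_n)^d$ is within $1/(n+1)$ of a member of $\mathcal B$, and that member occurs in every element of $Y_{n+1}$ at a position in $L_n\Z^d$. As $n$ is arbitrary, every orbit in $X$ is dense. The action is free, so $X$ is a Cantor set and $\varphi$ is a uniquely ergodic system.

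\medskip
\textbf{The frequencies.} We show that the following conditions on $F\in\mathcal F$ are equivalent:
\begin{enumerate}
\item[(a)] $\int F\,d\mu\in\Q\Pi$;
\item[(b)] $\Delta_F$ vanishes at all twins in $Y_\infty$;
\item[(c)] $\int F\,d\mu\in\Pi$.
\end{enumerate}

Assume (a). Choose $n$ such that $F$ has level $n$ and $(F_n,\kappa_n)=(F,\int F\,d\mu)$. By (\ref{eq:avoid}) and (\ref{eq:approx}), $n$ is not active. So $\Delta_F$ vanishes at all twins in $Y_n$, and (b) holds.

Assume (b). Let $F$ have level $n$, and let $y,y'\in Y_n$ be centered twins. For $k\geq n$, the cubes of the $k$th frame which meet $[0,M_n)^d$ are cubes of the $n$th frame, and they lie inside $[0,M_n)^d$. By Lemma \ref{lem:glue} and compactness, some element of $Y_\infty$ agrees with $y$ on $[0,M_n)^d$. Changing one label gives a twin in $Y_\infty$ which agrees with $y'$ there. Hence $\Delta_F(y,y')=0$. The integrand on the right of (\ref{eq:cell}) therefore satisfies (\ref{eq:null}) on $Y_n$, and Proposition \ref{prop:null} gives (c). Clearly (c) implies (a).

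Every function in $C(X,\Z)$ extends to an element of $\mathcal F$, so (1) follows. By the equivalence of (a) and (b), the map $F\mapsto\Delta_F$ embeds the quotient in (2) in a direct product of copies of $\Z$. Countable subgroups of such a product are free \cite{Specker}, which proves (2).

\medskip
\textbf{The traces.} Fix $i\in I$. Let $U_j\in A_\varphi$ be the canonical unitary with $U_jfU_j^*=f\circ\varphi^{e_j}$. Define $f_j\in C(X)$ by $f_j(z,x)=\exp\bigl(2\pi\sqrt{-1}\,q(x(0,j))_i\bigr)$, and put $V_j=f_jU_j$. By (\ref{eq:curv}),
\[
V_{2k-1}V_{2k}=\exp\bigl(2\pi\sqrt{-1}\,t_{i,k}\bigr)V_{2k}V_{2k-1}\qquad(1\leq k\leq m),
\]
and all other pairs of the $V_j$ commute. We obtain $m$ mutually commuting irrational rotation algebras in $A_\varphi$. The $k$th has a unique tracial state and contains a projection $E_k$ of trace $t_{i,k}$ \cite{Rieffel}. If a projection $E$ commutes with the $k$th algebra, then $a\mapsto\tau_\mu(aE)$ is a trace on it, so $\tau_\mu(E_kE)=t_{i,k}\tau_\mu(E)$. Hence the projection $E_1\cdots E_m$ has trace $P_i$, which proves (3).
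\end{proof}

\subsection{The systems with a given crossed product}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $d\geq4$, let $m=\lfloor d/2\rfloor$, and let $I$ be a nonempty countable set. There is a unital simple C*-algebra $A$ with a unique tracial state $\tau$ such that $\Lambda=\tau(K_0(A))$ satisfies
\[
\Lambda/m!\,\Lambda\cong\bigoplus_I\Z/m!\,\Z,
\]
and such that the following are equivalent for a subgroup $D$ of $\R$:
\begin{enumerate}
\item $D=D(\psi)$ for a free minimal Cantor $\Z^d$-system $\psi$ with $A_\psi\cong A$;
\item $m!\,\Lambda\subseteq D\subseteq\Lambda$.
\end{enumerate}
Consequently $\psi\mapsto D(\psi)/m!\,\Lambda$ is a bijection from the orbit equivalence classes of $\Z^d$-systems with crossed product $A$ onto the subgroups of $\bigoplus_I\Z/m!\,\Z$.
\end{theorem}

\begin{proof}
Let $\varphi$ be given by Proposition \ref{prop:base}. By part (2) of that proposition, $D(\varphi)=(D(\varphi)\cap\Q\Pi)\oplus W$ for some subgroup $W$, and then $\Q W\cap\Q\Pi=0$. Let $V_0$ consist of the elements of $\Q\Pi$ in which every $P_i$ has coefficient zero. By (\ref{eq:coeff}), $\Q\Pi=V_0\oplus\bigoplus_i\Q P_i$. Define
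\[
V=V_0\oplus\Q W,\qquad\Lambda=V\oplus\bigoplus_{i\in I}RP_i.
\]
Since $V$ is divisible, $m!\,\Lambda=V\oplus\bigoplus_i m!\,RP_i$. As $p$ does not divide $m!$, the quotient $\Lambda/m!\,\Lambda$ is a direct sum of cyclic groups of order $m!$, generated by the classes of the $P_i$.

Part (1) of Proposition \ref{prop:base} and (\ref{eq:coeff}) give $D(\varphi)\subseteq m!\,\Lambda$. By Proposition \ref{prop:bound} it follows that $\Lambda(\varphi)\subseteq\Lambda$. Since $\Lambda(\varphi)$ contains every $P_i$, we have $\Lambda(\varphi)+m!\,\Lambda=\Lambda$. So every group $D$ as in (2) satisfies the hypotheses of Theorem \ref{thm:split}. With $A$ the algebra of that theorem, (2) implies (1).

Conversely, a system $\psi$ with $A_\psi\cong A$ is uniquely ergodic and has $\Lambda(\psi)=\Lambda$, so (1) implies (2) by Proposition \ref{prop:bound}. The last assertion holds because uniquely ergodic systems are orbit equivalent exactly when their frequency groups are equal \cite{GMPS}.
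\end{proof}

\begin{corollary}
Isomorphism of crossed products implies orbit equivalence for all free minimal Cantor $\Z^d$-systems if and only if $d\leq3$. For each $d\geq4$ there are continuum many uniquely ergodic $\Z^d$-systems with isomorphic crossed products, no two of which are stably orbit equivalent.
\end{corollary}

\begin{proof}
In view of Proposition \ref{prop:bound}, it is enough to prove the second statement. Let $h:U\to U'$ be a stable orbit equivalence between uniquely ergodic systems $\psi$ and $\psi'$, with invariant measures $\mu$ and $\mu'$. The measure $\mu'\circ h$ is invariant under the orbit relation restricted to $U$, so it extends to a finite $\psi$-invariant measure. Hence it equals $\lambda\mu|_U$ for some $\lambda>0$. By minimality every clopen set is a finite disjoint union of translates of clopen subsets of $U$, and likewise for $U'$. Thus $D(\psi')=\lambda D(\psi)$, and in particular $\lambda^{-1}\in D(\psi)$. So only countably many frequency groups occur in the stable orbit equivalence class of $\psi$. When $I$ is infinite, Theorem \ref{thm:main} provides continuum many.
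\end{proof}

\begin{remark}
The systems constructed in Theorem \ref{thm:main} are extensions of the single system $\varphi$ which are one-to-one off countably many orbits. They are therefore all measurably conjugate, in addition to having isomorphic crossed products.
\end{remark}

\subsection{The ordered group $G(\varphi)$ and the crossed product}

When $d=1$, the ordered group $G(\varphi)$ is $K_0(A_\varphi)$. We conclude by showing that in every higher dimension it cannot be recovered from $A_\varphi$, although for $d\leq3$ its quotient $D(\varphi)$ can. The reason is a failure of cancellation, of a kind familiar from the theory of torsion-free abelian groups of finite rank.

\begin{theorem}\label{thm:G}
For every $d\geq2$ there are uniquely ergodic $\Z^d$-systems $\varphi_1$ and $\varphi_2$ such that $A_{\varphi_1}\cong A_{\varphi_2}$, while $G(\varphi_1)$ and $G(\varphi_2)$ are not isomorphic as ordered groups, even if the order units are ignored.
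\end{theorem}

\begin{proof}
Put $N=2^{d-1}$. Choose a prime $\ell>2^N+1$ and a prime $s\equiv1 \bmod\ell$. For $k=1,2$ let
\[
H_k=\{(a,b)\in\Z[1/s]\oplus\Z:\ b\equiv ka \bmod\ell\}.
\]
Declare a nonzero element positive when $a>0$, and take the order unit $(\ell,0)$. Then $H_k$ is a noncyclic simple dimension group with unique state $a/\ell$. By \cite{HPS} it equals $G(\chi_k)=K_0(A_{\chi_k})$ for a uniquely ergodic $\Z$-system $\chi_k$, and $K_1(A_{\chi_k})=\Z$.

Let $\zeta$ be the coordinatewise action of $\Z^{d-1}$ on a product of $d-1$ Sturmian systems, with algebraically independent angles $\vartheta_1,\ldots,\vartheta_{d-1}$. The $j$th factor has $K_0=G=\Z+\Z\vartheta_j$ and $K_1=\Z$ \cite{PSS}. Hence $G(\zeta)=\Z^N$, and integration sends its basis to the $N$ squarefree monomials in the $\vartheta_j$. By the K\"unneth theorem, $K_0(A_\zeta)=\Z^{n_0}$ and $K_1(A_\zeta)=\Z^{n_1}$ with $n_0,n_1\geq1$. Let $\varphi_k$ be the product action $\chi_k\times\zeta$ of $\Z\times\Z^{d-1}$. It is a uniquely ergodic system, and
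\[
G(\varphi_k)=H_k^N,\qquad K_0(A_{\varphi_k})=H_k^{n_0}\oplus\Z^{n_1},\qquad K_1(A_{\varphi_k})=H_k^{n_1}\oplus\Z^{n_0}.
\]
The summand $\Z^{n_1}$ of $K_0$ is generated by Bott elements of pairs of commuting unitaries, which have trace zero. So the trace is a function of the $a$-coordinates alone, and it is the same function for $k=1$ and $k=2$.

We first compare the crossed products. The map $((a,b),c)\mapsto(a,(b,\ell c))$ identifies $H_k\oplus\Z$ with
\[
\{(a,w)\in\Z[1/s]\oplus\Z^2:\ w\equiv(ka,0) \bmod\ell\}.
\]
Apply to $w$ a matrix in $SL_2(\Z)$ with first column $(2,\ell)$. This gives an isomorphism $H_1\oplus\Z\to H_2\oplus\Z$ which preserves $a$ and the order unit. Using one spare copy of $\Z$ repeatedly, we replace the copies of $H_1$ by copies of $H_2$ one at a time, both in $K_0$ and in $K_1$. The resulting map on $K_0$ preserves the trace. It also preserves the class of the unit, which is a fixed integral combination of the order units of the copies of $H_k$. By Theorem \ref{thm:class}, $A_{\varphi_1}\cong A_{\varphi_2}$.

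Now suppose that $\Phi:H_1^N\to H_2^N$ is an order isomorphism. Each group has a unique state up to scaling, so $\Phi$ multiplies the state by some $\lambda>0$. Then multiplication by $\lambda$ is an automorphism of the $\Z[1/s]$-span of the squarefree monomials in the $\vartheta_j$. So $\lambda$ is algebraic and lies in $\Q(\vartheta_1,\ldots,\vartheta_{d-1})$. It is therefore rational, and hence an integral power of $s$. The state determines $a\in\Z[1/s]^N$, so
\[
\Phi(a,b)=(\lambda a,\ Ca+Mb)
\]
for rational matrices $C$ and $M$. The elements $(\ell a,0)$ are divisible in $H_1^N$ by every power of $s$, which forces $C=0$. Both groups project onto $\Z^N$ in the $b$-coordinate, so $M\in GL_N(\Z)$. For $b\in\Z^N$ we have $(b,b)\in H_1^N$, and therefore $Mb\equiv2\lambda b\equiv2b \bmod\ell$. Taking determinants gives $2^N\equiv\pm1 \bmod\ell$, contrary to the choice of $\ell$.
\end{proof}

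\begin{thebibliography}{99}

\bibitem{ADRS} E. Akkermans, Y. Don, J. Rosenberg and C. L. Schochet, \emph{Relating diffraction and spectral data of aperiodic tilings: towards a Bloch theorem}, J. Geom. Phys. \textbf{165} (2021); arXiv:2007.15961.

\bibitem{BBG} J. Bellissard, R. Benedetti and J.-M. Gambaudo, \emph{Spaces of tilings, finite telescopic approximations and gap-labeling}, Comm. Math. Phys. \textbf{261} (2006), 1--41.

\bibitem{BKL} J. Bellissard, J. Kellendonk and A. Legrand, \emph{Gap-labelling for three-dimensional aperiodic solids}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001), 521--525.

\bibitem{BO} M.-T. Benameur and H. Oyono-Oyono, \emph{Gap-labelling for quasi-crystals (proving a conjecture by J. Bellissard)}, Operator algebras and mathematical physics, Theta, Bucharest, 2003, 11--22.

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

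\bibitem{GMPS} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Z^d$-systems}, Invent. Math. \textbf{179} (2010), 119--158.

\bibitem{GPS} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Topological orbit equivalence and C*-crossed products}, J. Reine Angew. Math. \textbf{469} (1995), 51--111.

\bibitem{HPS} R. H. Herman, I. F. Putnam and C. F. Skau, \emph{Ordered Bratteli diagrams, dimension groups and topological dynamics}, Internat. J. Math. \textbf{3} (1992), 827--864.

\bibitem{JK} K. Jacobs and M. Keane, \emph{0-1-sequences of Toeplitz type}, Z. Wahrscheinlichkeitstheorie verw. Gebiete \textbf{13} (1969), 123--131.

\bibitem{KP} J. Kaminker and I. F. Putnam, \emph{A proof of the gap labeling conjecture}, Michigan Math. J. \textbf{51} (2003), 537--546.

\bibitem{LO} F. Latr\'emoli\`ere and N. Ormes, \emph{C*-algebraic characterization of bounded orbit injection equivalence for minimal free Cantor systems}, arXiv:0903.1881.

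\bibitem{Lightwood} S. Lightwood and N. Ormes, \emph{Bounded orbit injections and suspension equivalence for minimal $\Z^2$ actions}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 153--182.

\bibitem{LRT} J. Liu, J. Rosenberg and R. Trevi\~no, \emph{New results on tilings via cup products and Chern characters on tiling spaces}, arXiv:2409.18789.

\bibitem{Matui} H. Matui, \emph{HK and GL}, arXiv:2607.00577.

\bibitem{Phillips05} N. C. Phillips, \emph{Crossed products of the Cantor set by free minimal actions of $\Z^d$}, Comm. Math. Phys. \textbf{256} (2005), 1--42.

\bibitem{Phillips07} N. C. Phillips, \emph{Examples of different minimal diffeomorphisms giving the same C*-algebras}, Israel J. Math. \textbf{160} (2007), 189--217.

\bibitem{PSS} I. F. Putnam, K. Schmidt and C. F. Skau, \emph{C*-algebras associated with Denjoy homeomorphisms of the circle}, J. Operator Theory \textbf{16} (1986), 99--126.

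\bibitem{Rieffel} M. A. Rieffel, \emph{C*-algebras associated with irrational rotations}, Pacific J. Math. \textbf{93} (1981), 415--429.

\bibitem{Specker} E. Specker, \emph{Additive Gruppen von Folgen ganzer Zahlen}, Portugal. Math. \textbf{9} (1950), 131--140.

\bibitem{Szabo} G. Szab\'o, \emph{The Rokhlin dimension of topological $\Z^m$-actions}, Proc. Lond. Math. Soc. \textbf{110} (2015), 673--694.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. \textbf{185} (2017), 229--284.

\end{thebibliography}

\end{document}
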